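\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\lp}{\mathrm{LP}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Lscr}{\mathcal{L}}

\title{The integrality ratio of node-weighted ATSP is at most 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every solution $x$ of the classic linear programming relaxation of the asymmetric traveling salesman problem can be rounded to a tour that enters each vertex $v$ at most $\lceil x(\delta^-(v))\rceil+1$ times.
For unweighted digraphs, and more generally for node-weighted instances, this lowers the upper bound on the integrality ratio from $3+2\sqrt2\approx 5.83$ to $3$.
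On the instances whose LP value equals the total node weight, the integrality ratio is exactly $2$.
The bound of $3$ also holds for covering the vertices by $k$ walks from $s$ to $t$, for every $k$.
For general costs we obtain twice the LP value plus a term that depends on how the dual solution is nested.
\end{abstract}

\section{Introduction}

In the asymmetric traveling salesman problem (ATSP) we want to find a cheapest closed walk through all vertices of a digraph with non-negative edge costs.
A central question is how well the classic linear programming relaxation describes this problem.
Charikar, Goemans, and Karloff~\cite{ChaGK06} proved that its integrality ratio is at least $2$, and no worse instances have been found since.

On the other side, the logarithmic bound of Frieze, Galbiati, and Maffioli~\cite{FriGM82} was first improved asymptotically by Asadpour, Goemans, M\k{a}dry, Oveis Gharan, and Saberi~\cite{AsaXX17}.
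The first constant bound is due to Svensson, Tarnawski, and V\'egh~\cite{SveTV20}.
Traub and Vygen reduced it to $22$~\cite{TraV22} and then to $17$~\cite{TraV25}.
Vygen~\cite{Vyg26} obtained a bound below $14.7$, and Hajiaghayi and Yun~\cite{HajY26} a bound below $12.27$.

All these constant bounds build on Svensson's algorithm~\cite{Sve15} for \emph{node-weighted} instances, in which one pays a fixed amount for every visit of a vertex.
Unweighted digraphs are the basic example, and the two classes have the same integrality ratio~\cite{KohTV20}.
The lower bound of $2$ holds already here~\cite{BoyEM15,KohTV20}.
The upper bound for this case went from $13$~\cite{Sve15} to $8$~\cite{TraV25} and to $3+2\sqrt2$~\cite{Vyg26}.

We give a different and short argument, which controls the number of visits of every single vertex.
It shows that a node-weighted instance with total node weight $w(V)$ has a tour of cost at most $\lp+2w(V)\le 3\,\lp$, where $\lp$ is the value of the relaxation.
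If $\lp=w(V)$, we get a tour of cost at most $2\,\lp$, and this is best possible.
For general costs, the factor $2$ holds whenever the sets in the support of an optimum dual solution are pairwise disjoint, and the factor $h+1$ holds if they are nested to depth $h$.

Two limitations should be stated at the outset.
We do not determine the integrality ratio for general costs, and our bound improves on~\cite{HajY26} only if the dual solution is not too deeply nested.
Moreover, our proof does not yield a polynomial-time algorithm.

\section{Outline}

Let $G=(V,E)$ be a strongly connected digraph with $|V|\ge2$, and let $c:E\to\mathbb R_{\ge0}$.
For $U\subseteq V$ we write $\delta^-(U)$ and $\delta^+(U)$ for the sets of edges that enter and leave $U$, and $\delta(U)$ for their union.
A function is extended to sets by summation, and $[\,\cdot\,]$ is $1$ if the enclosed statement is true and $0$ otherwise.
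A \emph{tour} is a multi-set $F$ of edges for which $(V,F)$ is connected and Eulerian.
The relaxation is
\begin{equation}\label{eq:lp}
\begin{aligned}
\min\ c(x)\quad\text{s.t.}\quad x(\delta^-(v))&=x(\delta^+(v)) &&\text{for } v\in V\\
x(\delta^-(U))&\ge 1 &&\text{for } \emptyset\ne U\subsetneq V\\
x_e&\ge0 &&\text{for } e\in E.
\end{aligned}
\tag{ATSP LP}
\end{equation}
The instance is \emph{node-weighted} if there is $w:V\to\mathbb R_{\ge0}$ with $c(e)=w(v)$ for all $v\in V$ and $e\in\delta^-(v)$.
(Charging the weight on the leaving edges, or half on either side, gives every circulation the same cost.)

As in~\cite{AsaXX17}, our tour is a spanning tree together with a flow that restores the degree balance.
There the tree is required to be \emph{thin}, that is, to have few edges in every cut.
An, Kleinberg, and Shmoys~\cite{AnKS10} used thin trees to bound the number of visits of each vertex.
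With the strong thin tree theorem~\cite{OAI26}, this approach gives bounds of the kind we seek, up to an unspecified constant factor.

We ask for less than thinness.
If the tree is an arborescence, the existence of the balancing flow depends only on its out-degrees, and the condition on these is submodular.
In Section~\ref{sect:arborescence} we prove that such a condition can be met whenever it leaves room for the most obvious obstruction.
This is the main step.
The proof is a nested exchange argument, in the tradition of Haxell's theorem on independent transversals~\cite{Hax95} and of the work of Win~\cite{Win89} and F\"urer and Raghavachari~\cite{FurR94} on spanning trees of small degree.
Arborescences with bounds on individual out-degrees were studied by Bang-Jensen, Thomass\'e, and Yeo~\cite{BanTY03} and by Bansal, Khandekar, and Nagarajan~\cite{BanKN09}.
For tours we need bounds on all vertex sets simultaneously.

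In Section~\ref{sect:balance} we add the flow and show that every LP solution provides the required room.
In Section~\ref{sect:laminar} we apply this to each set of a laminar dual solution.
Section~\ref{sect:lower} contains the matching lower bound, and Section~\ref{sect:main} collects the consequences.

\section{Arborescences with submodular degree bounds}\label{sect:arborescence}

In this section $G=(V,E)$ is any digraph with a vertex $r$ from which all vertices are reachable.
An \emph{arborescence} is always spanning and rooted at $r$, and we identify it with its edge set.
For an arborescence $T$, let $d_T(v)$ be the number of edges of $T$ that leave $v$, and let $T_v$ be the set consisting of $v$ and its descendants.
The \emph{root path} of $v$ is the $r$-$v$-path in $T$.

\begin{definition}
Let $S\subseteq V$.
A nonempty set $U\subseteq V\setminus(S\cup\{r\})$ is \emph{guarded} by $S$ if all edges of $G$ that enter $U$ have their tail in $S$.
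We denote by $\kappa(S)$ the maximum number of pairwise disjoint sets that are guarded by $S$.
\end{definition}

Every arborescence $T$ satisfies $d_T(S)\ge\kappa(S)$.
The goal of this section is the following approximate converse.

\begin{theorem}\label{thm:arborescence}
Let $b:2^V\to\mathbb Z$ be submodular with $b(\emptyset)=0$ and
\begin{equation}\label{eq:room}
b(S)\ \ge\ |S|+\kappa(S)-1\qquad\text{for all }\emptyset\ne S\subseteq V.
\end{equation}
Then there is an arborescence $T$ with $d_T(S)\le b(S)$ for all $S\subseteq V$.
\end{theorem}

\subsection{Twigs}

To lower the out-degrees in a set $S$, we will only move vertices that have no descendant in $S$.

\begin{definition}
Let $T$ be an arborescence and $S\subseteq V$.
A set $T_w$ with $w\ne r$ is an \emph{$S$-twig} if the parent of $w$ belongs to $S$ and $T_w\cap S=\emptyset$.
An \emph{access path} for this twig is a path in $G-S$ that starts outside $T_w$ and ends in $w$.
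\end{definition}

The next lemma explains the form of \eqref{eq:room}.

\begin{lemma}\label{lem:twig}
Let $T$ be an arborescence and $\emptyset\ne S\subseteq V$ with $d_T(S)\ge|S|+\kappa(S)$.
Then some $S$-twig has an access path.
\end{lemma}

\begin{proof}
Consider an edge $(s,w)\in T$ with $s\in S$ for which $T_w$ is not an $S$-twig.
Assign to it a vertex $a\in T_w\cap S$ of minimum depth.
Then $(s,w)$ is the last edge with tail in $S$ on the root path of $a$.
So different edges are assigned different vertices, and a vertex of minimum depth in $S$ is never assigned.
Hence there are at most $|S|-1$ such edges, and the number of $S$-twigs is at least $d_T(S)-|S|+1\ge\kappa(S)+1$.

The $S$-twigs are pairwise disjoint: if one were properly contained in another, the larger one would contain a vertex of $S$.
Now let $T_w$ be an $S$-twig without an access path, and let $U$ be the set of vertices from which $w$ is reachable in $G-S$.
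Then $w\in U\subseteq T_w$, and $U$ is guarded by $S$.
Therefore at most $\kappa(S)$ twigs have no access path.
\end{proof}

\subsection{Tight sets}

For the rest of this section we assume that Theorem~\ref{thm:arborescence} fails for $b$.
Define the \emph{excess} $\ex_T(S):=d_T(S)-b(S)$.
It is an integral supermodular function of $S$ with $\ex_T(\emptyset)=0$.
Our assumption says that
\[
\nu\ :=\ \min_T\ \max_{S\subseteq V}\ \ex_T(S)\ \ge\ 1.
\]
We call $T$ \emph{optimal} if it attains the minimum.
For an optimal $T$, a set $S$ is \emph{$T$-tight} if $\ex_T(S)=\nu$, and a vertex is \emph{$T$-free} if no $T$-tight set contains it.
The $T$-tight sets are nonempty, and by supermodularity they are closed under intersection and union.

If $e=(u,v)\in E$ and $u\notin T_v$, then $v\ne r$, and we may replace the edge of $T$ that enters $v$ by $e$.
The result is an arborescence, which we denote by $T[e]$.

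\begin{lemma}\label{lem:move}
Let $T$ be optimal, and let $e=(u,v)\in E$ be such that $u\notin T_v$ and $u$ is $T$-free.
Let $s$ be the parent of $v$ in $T$.
Then $T[e]$ is optimal, and $s$ is $T[e]$-free.
\end{lemma}

\begin{proof}
For every $X\subseteq V$ we have $\ex_T(X)+[u\in X]\le\nu$, because $u$ is $T$-free.
Hence
\[
\ex_{T[e]}(X)\ =\ \ex_T(X)+[u\in X]-[s\in X]\ \le\ \nu-[s\in X].\qedhere
\]
\end{proof}

\begin{definition}\label{def:release}
Let $T$ and $T'$ be optimal arborescences in which the vertices of a set $S$ have the same root paths.
\begin{itemize}\itemsep0pt
\item We say that $T'$ is \emph{$S$-equivalent} to $T$ if $T$ and $T'$ have the same edges with tail in $S$.
\item We say that $T'$ is an \emph{$S$-release} of $T$ \emph{at $s\in S$} if $s$ is $T'$-free and the edges of $T'$ with tail in $S$ are those of $T$, except for one missing edge, whose tail is $s$.
\end{itemize}
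\end{definition}

Two facts follow directly from the definition.
An $S$-release of an arborescence that is $S$-equivalent to $T$ is an $S$-release of $T$.
Moreover, if $S\subseteq S^+$, then an $S^+$-release of $T$ at $s$ is an $S$-release of $T$ if $s\in S$, and it is $S$-equivalent to $T$ otherwise.

A release can change the out-degrees outside $S$ considerably.
Nevertheless, we keep control of the tight sets.

\begin{lemma}\label{lem:uncross}
Let $T$ be optimal, let $S$ be $T$-tight, and let $T'$ be an $S$-release of $T$ at $s$.
If $X$ is $T'$-tight, then $X\cap S$ is $T$-tight and does not contain $s$.
\end{lemma}

\begin{proof}
Since $s$ is $T'$-free, we have $s\notin X$ and $\ex_{T'}(X\cup S)\le\nu-1$.
We also have $\ex_{T'}(S)=\nu-1$.
The functions $d_T$ and $d_{T'}$ agree on $S\setminus\{s\}$, and so
\[
\ex_T(X\cap S)\ =\ \ex_{T'}(X\cap S)\ \ge\ \ex_{T'}(X)+\ex_{T'}(S)-\ex_{T'}(X\cup S)\ \ge\ \nu.\qedhere
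\]
\end{proof}

\subsection{Releasing an edge}

We now show that a release always exists.
The plan is to take a twig apart along an access path, one vertex at a time.
Whenever the next step is blocked by a tight set, we add that set to $S$ and call for a release of the larger set.

\begin{lemma}\label{lem:release}
Let $T$ be optimal and let $S$ be $T$-tight.
Then $T$ has an $S$-release.
\end{lemma}

\begin{proof}
We use induction on $|V\setminus S|$, for all optimal arborescences at once.
Suppose that $T$ has no $S$-release.

Consider the triples $(T',w,P)$ in which $T'$ is $S$-equivalent to $T$, the set $T'_w$ is an $S$-twig of $T'$, and $P$ is an access path for it.
By \eqref{eq:room} we have $d_T(S)=b(S)+\nu\ge|S|+\kappa(S)$, so Lemma~\ref{lem:twig} yields such a triple with $T'=T$.
Call a triple \emph{minimal} if $P$ has as few edges as possible among all triples.
In a minimal triple, all vertices of $P$ except the first belong to $T'_w$.

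\medskip\noindent
\textbf{Claim:} In a minimal triple $(T',w,P)$, the first vertex of $P$ is not $T'$-free.

\smallskip
Let $e=(u,v)$ be the first edge of $P$, and suppose that $u$ is $T'$-free.
We have $u\notin T'_w\supseteq T'_v$, so $T'[e]$ is an optimal arborescence by Lemma~\ref{lem:move}.
As $T'_v\cap S=\emptyset$, the root paths of the vertices in $S$ do not change.
The tail $u$ of the new edge is not in $S$.

If $v=w$, the removed edge has its tail in $S$.
By Lemma~\ref{lem:move}, $T'[e]$ is then an $S$-release of $T'$ and thus of $T$, a contradiction.

If $v\ne w$, the removed edge has its tail in $T'_w$, which is disjoint from $S$.
So $T'[e]$ is $S$-equivalent to $T$.
In $T'[e]$, the set consisting of $w$ and its descendants is $T'_w\setminus T'_v$.
This is an $S$-twig that does not contain $v$, and the $v$-$w$-subpath of $P$ is an access path for it.
This contradicts minimality and proves the Claim.

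\medskip
Fix a minimal triple $(T',w,P)$, and let $u$ be the first vertex of $P$.
By the Claim, $u$ belongs to a $T'$-tight set.
Let $C$ be the intersection of all $T'$-tight sets that contain $u$.
Both $C$ and $S$ are $T'$-tight, and hence so is $S^+:=S\cup C$.
Since $u\in S^+\setminus S$, the induction hypothesis yields an $S^+$-release $T''$ of $T'$, say at $s$.
If $s\in S$, then $T''$ is an $S$-release of $T$, which we excluded.
So $s\in C\setminus S$, and $T''$ is $S$-equivalent to $T$.

Next we check that $(T'',w,P)$ is again a triple.
The edge of $T'$ that enters $w$ has its tail in $S$, so it also belongs to $T''$.
The vertices of $S\cup\{u\}\subseteq S^+$ have the same root paths in $T'$ and $T''$.
None of these paths contains $w$, because $T'_w$ is disjoint from $S\cup\{u\}$.
Hence $T''_w$ is an $S$-twig of $T''$ with $u\notin T''_w$, and $P$ is an access path for it.

The triple $(T'',w,P)$ is minimal because its path is still $P$.
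By the Claim, $u$ belongs to a $T''$-tight set $X$.
By Lemma~\ref{lem:uncross}, the set $X\cap S^+$ is $T'$-tight and does not contain $s$.
But it contains $u$, and therefore it contains $C$, while $s\in C$.
This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arborescence}]
Suppose $\nu\ge1$.
Let $T$ be optimal, and let $S$ be an inclusionwise minimal $T$-tight set.
Lemma~\ref{lem:release} yields an $S$-release $T'$ of $T$.
As $T'$ is optimal, there is a $T'$-tight set $X$.
By Lemma~\ref{lem:uncross}, $X\cap S$ is a $T$-tight proper subset of $S$, contradicting the choice of $S$.
\end{proof}

\section{Restoring the degree balance}\label{sect:balance}

We keep the setting of Section~\ref{sect:arborescence}.
For $S\subseteq V$, let $\partial S$ be the set of vertices in $S$ that are the head of an edge in $\delta^-(S)$.
For a multi-set $F$ of edges, $F(\delta^-(v))$ and $F(\delta^+(v))$ denote the in-degree and the out-degree of $v$.
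We allow an arbitrary prescribed imbalance $\beta$, so that tours and walks with distinct endpoints can be treated together.

\begin{lemma}\label{lem:balance}
Let $\beta:V\to\mathbb Z$ with $\beta(V)=0$, and let $u:V\to\mathbb Z_{\ge0}$.
Suppose that
\begin{equation}\label{eq:cover}
\kappa(S)+\beta(S)-[r\notin S]\ \le\ u(\partial S)\qquad\text{for all }\emptyset\ne S\subseteq V.
\end{equation}
Then there is a multi-set $F$ of edges that contains an arborescence and satisfies, for all $v\in V$,
\[
F(\delta^-(v))-F(\delta^+(v))=\beta(v)\qquad\text{and}\qquad F(\delta^-(v))\le u(v)+[v\ne r].
\]
\end{lemma}

\begin{proof}
Let $N[v]$ consist of $v$ and the tails of the edges that enter $v$.
Then
\[
u(\partial S)\ =\ \sum_{v\in V}u(v)\,\bigl([v\in S]-[N[v]\subseteq S]\bigr).
\]
The function $S\mapsto[N[v]\subseteq S]$ is supermodular, so $S\mapsto u(\partial S)$ is submodular.
Thus
\[
b(S)\ :=\ |S|-[r\in S]-\beta(S)+u(\partial S)
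\]
is integral and submodular, with $b(\emptyset)=0$.
For this function, \eqref{eq:room} is the same as \eqref{eq:cover}.
Let $T$ be an arborescence as in Theorem~\ref{thm:arborescence}, and set $\lambda(v):=\beta(v)+d_T(v)-[v\ne r]$.
Then $\lambda(V)=0$ and $\lambda(S)\le u(\partial S)$ for all $S\subseteq V$.

It suffices to find an integral $f\ge0$ with $f(\delta^-(v))-f(\delta^+(v))=\lambda(v)$ and $f(\delta^-(v))\le u(v)$ for all $v$.
We then obtain $F$ by adding $f(e)$ copies of each edge $e$ to $T$.

To find $f$, add for each $v\in V$ a vertex $v'$ with demand zero and an edge $(v',v)$ of capacity $u(v)$.
Redirect all edges in $\delta^-(v)$ to $v'$, and give them infinite capacity.
By Gale's theorem (see~\cite[Chapter~11]{Sch03}), an integral flow meeting the demands $\lambda$ exists if, for every vertex set $X$ of this network, the edges that enter $X$ have total capacity at least $\lambda(X\cap V)$.
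Let $S:=X\cap V$.
If no edge of infinite capacity enters $X$, then $v'\notin X$ for all $v\in\partial S$.
So the capacity is at least $u(\partial S)\ge\lambda(S)$, as required.
\end{proof}

Now we bring in the LP solution.
The edges into disjoint sets guarded by $S$ leave $S$, and flow conservation turns this into a statement on the edges that enter $S$.

\begin{theorem}\label{thm:visits}
Let $G=(V,E)$ be a digraph, $r\in V$, and $x\in\mathbb R_{\ge0}^E$.
Suppose that $\beta(v):=x(\delta^-(v))-x(\delta^+(v))$ is an integer for all $v\in V$, and that $x(\delta^-(U))\ge1$ for all $\emptyset\ne U\subseteq V\setminus\{r\}$.
Then there is a multi-set $F$ of edges such that
\begin{enumerate}[(i)]\itemsep0pt
\item $(V,F)$ is connected;
\item $F(\delta^-(v))-F(\delta^+(v))=\beta(v)$ for all $v\in V$;
\item $F(\delta^-(v))\le\lceil x(\delta^-(v))\rceil+1$ for all $v\ne r$, and $F(\delta^-(r))\le x(\delta^-(r))$.
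\end{enumerate}
In particular, for every solution $x$ of \eqref{eq:lp} there is a tour that enters each vertex $v$ at most $\lceil x(\delta^-(v))\rceil+1$ times.
\end{theorem}

\begin{proof}
By the cut constraints, all vertices are reachable from $r$.
Set $u(r):=\lfloor x(\delta^-(r))\rfloor$ and $u(v):=\lceil x(\delta^-(v))\rceil$ for $v\ne r$.
Let $\emptyset\ne S\subseteq V$.
If $U$ is guarded by $S$, then $\delta^-(U)\subseteq\delta^+(S)$ and $x(\delta^-(U))\ge1$.
Disjoint sets are entered by different edges, so $\kappa(S)\le x(\delta^+(S))$.
Therefore
\[
\kappa(S)+\beta(S)\ \le\ x(\delta^+(S))+\beta(S)\ =\ x(\delta^-(S))\ \le\ \sum_{v\in\partial S}x(\delta^-(v))\ <\ u(\partial S)+1.
\]
Since $\kappa(S)+\beta(S)$ and $u(\partial S)$ are integers, \eqref{eq:cover} holds, and Lemma~\ref{lem:balance} applies.
\end{proof}

\section{Strongly laminar instances}\label{sect:laminar}

For general costs we use the normal form of Traub and Vygen~\cite{TraV22}, which refines that of~\cite{SveTV20}.
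A \emph{strongly laminar instance} $(G,\Lscr,x,y)$ consists of
\begin{itemize}\itemsep0pt
\item a strongly connected digraph $G=(V,E)$;
\item a laminar family $\Lscr$ of nonempty proper subsets of $V$, each of which induces a strongly connected subgraph;
\item a solution $x$ of \eqref{eq:lp} with $x_e>0$ for all $e\in E$ and $x(\delta^-(L))=1$ for all $L\in\Lscr$; and
\item weights $y_L>0$ for $L\in\Lscr$.
\end{itemize}
Its cost function is $c(e)=\sum_{L\in\Lscr:\,e\in\delta(L)}y_L$, and its LP value is $\lp=\sum_{L\in\Lscr}2y_L$.
It is shown in \cite[Section~3]{TraV22} that every instance of ATSP gives rise to a strongly laminar instance on a spanning subgraph, with the same LP value, in which every tour has its original cost.
Here $y$ is part of an optimum dual solution.

A \emph{visit} of a walk to a set $L$ is a maximal subwalk inside $L$.
For $W\in\Lscr$ and a walk $Q$ in $G[W]$, define
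\[
c_W(Q)\ :=\sum_{L\in\Lscr:\,L\subsetneq W}2y_L\cdot(\text{number of visits of $Q$ to $L$}).
\]
Let $D_W$ be the smallest number such that any two vertices $s,t\in W$ are joined by an $s$-$t$-walk $Q$ in $G[W]$ with $c_W(Q)\le D_W$.
This is essentially the quantity $D_W$ of~\cite{TraV22}.
Repeated visits to a set $L$ can be merged by a path in $G[L]$.
Doing so for larger sets first shows
\begin{equation}\label{eq:D}
D_W\ \le\sum_{L\in\Lscr:\,L\subsetneq W}2y_L.
\end{equation}

The next lemma covers a set of $\Lscr$ by a walk with prescribed endpoints.
The first vertex is arbitrary, although $x$ need not send a full unit of flow from it to the other vertices inside the set.

\begin{lemma}\label{lem:inside}
Let $W\in\Lscr$ and $s,t\in W$, where $t$ is the tail of an edge in $\delta^+(W)$.
Then there is an $s$-$t$-walk $Q$ in $G[W]$ that contains all vertices of $W$ and satisfies
\[
c_W(Q)\ \le\sum_{L\in\Lscr:\,L\subsetneq W}(4y_L+D_L).
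\]
\end{lemma}

\begin{proof}
We use induction on $|W|$; the case $|W|=1$ is trivial.
The \emph{children} of $W$ are the maximal sets $L\in\Lscr$ with $L\subsetneq W$.
Let $G'$ result from $G[W]$ by contracting each child, and regard the vertices of $G'$ as subsets of $W$.
This digraph is strongly connected.
Let $r$ and $r'$ be its vertices that contain $s$ and $t$, respectively.
For every vertex $A$ of $G'$ set
\[
\beta(A):=[A=r']-[A=r]\qquad\text{and}\qquad u(A):=\lceil x(\delta_G^-(A))\rceil.
\]
Note that $u(L)=1$ for each child $L$.

For a nonempty set $S$ of vertices of $G'$, condition \eqref{eq:cover} reads
\begin{equation}\label{eq:inside}
\kappa(S)+[r'\in S]\ \le\ u(\partial S)+1.
\end{equation}
Let $Y\subseteq W$ be the union of the vertices of $G'$ that are not in $S$.
A set guarded by $S$ corresponds to a subset of $Y$ all of whose entering edges in $G$ belong to $\delta^-_G(Y)$.
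Hence
\[
\kappa(S)\ \le\ x(\delta_G^-(Y))\ =\ x(\delta_G^+(Y))\ \le\ u(\partial S)+x\bigl(\delta_G^+(Y)\cap\delta_G^+(W)\bigr).
\]
The last term is at most $x(\delta_G^+(W))=1$.
If $r'\in S$, then it is less than $1$, because $t\notin Y$ and some edge with positive $x$-value leaves $W$ at $t$.
As $\kappa(S)$ and $u(\partial S)$ are integers, \eqref{eq:inside} follows.

By Lemma~\ref{lem:balance}, $G'$ has an $r$-$r'$-walk that contains all vertices and in which each child occurs at most twice.
(This includes the case that $r$ is a child: it is entered at most once, in addition to being the start.)
Each occurrence of a child $L$ comes with a first vertex in $L$, which is $s$ or the head of the preceding edge.
It also comes with a last vertex in $L$, which is $t$ or the tail of the next edge.
In either case, the last vertex is the tail of an edge in $\delta^+_G(L)$.

We replace one occurrence of $L$ by a walk given by the induction hypothesis.
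If there is a second occurrence, we replace it by a walk $Q'$ in $G[L]$ with $c_L(Q')\le D_L$.
In the resulting walk $Q$, the set $L$ and its subsets contribute at most $4y_L+D_L+\sum_{L'\in\Lscr:\,L'\subsetneq L}(4y_{L'}+D_{L'})$ to $c_W(Q)$.
Summing over all children completes the proof.
\end{proof}

\begin{theorem}\label{thm:laminar}
Every strongly laminar instance has a tour of cost at most $2\,\lp+\sum_{L\in\Lscr}D_L$.
\end{theorem}

\begin{proof}
Contract the maximal sets of $\Lscr$.
Then $x$ induces a solution of \eqref{eq:lp} for the contracted digraph.
By Theorem~\ref{thm:visits}, this digraph has a tour that enters each contracted set at most twice.
Take a corresponding closed walk.
For each maximal set $L$, replace one occurrence by a walk from Lemma~\ref{lem:inside}, and a possible second occurrence by a walk $Q'$ in $G[L]$ with $c_L(Q')\le D_L$.
The cost of a closed walk is $\sum_{L\in\Lscr}2y_L\cdot(\text{number of times it enters }L)$.
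So the resulting tour costs at most $\sum_{L\in\Lscr}(4y_L+D_L)$.
\end{proof}

\section{A matching lower bound}\label{sect:lower}

Every node-weighted instance satisfies $\lp\ge w(V)$.
We show that the lower bound of $2$ holds even if $\lp=w(V)$.
The construction is a version of those in \cite{ChaGK06,BoyEM15,KohTV20}; we include it because we need this additional property.

\begin{lemma}\label{lem:lower}
For every $\varepsilon>0$ there is an unweighted digraph with $\lp=|V|$ in which every tour has at least $(2-\varepsilon)|V|$ edges.
\end{lemma}

\begin{proof}
Let $m$ and $h$ be positive integers.
We define digraphs $H_0,\dots,H_h$, each with a first and a second terminal.
The digraph $H_0$ is a single vertex of weight $0$, which serves as both terminals.
For $i\ge1$, take copies $K_1,\dots,K_m$ of $H_{i-1}$, where $K_j$ has terminals $a_j$ and $b_j$.
Add new vertices $z_0,\dots,z_m$ of weight $m^{i-1}$ each, and the edges
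\[
(z_{j-1},a_j),\quad(a_j,z_j),\quad(z_j,b_j),\quad(b_j,z_{j-1})\qquad(j=1,\dots,m).
\]
The result is $H_i$, with terminals $z_0$ and $z_m$.
It is connected and Eulerian.
For $i\ge1$, let $H_i^+$ arise from $H_i$ by adding the edges $(z_0,z_m)$ and $(z_m,z_0)$.
Let $G:=H_h^+$.
All in-degrees and out-degrees in $G$ are $2$, and $w(V)=h(m+1)m^{h-1}$.

We first show by induction on $i$ that every cut of $H_i^+$ has at least four edges.
If the cut splits no $K_j$, it is a cut of the bidirected cycle obtained by contracting $K_1,\dots,K_m$.
If it splits $K_j$ but does not separate $a_j$ from $b_j$, we apply the induction hypothesis to $K_j$.
If it separates $a_j$ from $b_j$, it contains two edges of $K_j$, one edge incident to $z_{j-1}$, and one edge incident to $z_j$.
Hence $x\equiv\frac12$ is a solution of \eqref{eq:lp} for $G$, with $x(\delta^-(v))=1$ for all $v$.
In particular, $\lp=w(V)$.

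Now let $F$ be a tour in $G$, and let $K$ be a copy of $H_i$ with $i\ge1$.
Let $N(K)$ be the out-degree minus the in-degree of the first terminal of $K$, counting only the edges of $F$ inside $K$.
For copies of $H_0$ we set $N:=0$.
Let $t_j$ be the number of edges of $F$ between $z_{j-1}$ and $K_j$, and $t_j'$ the number between $K_j$ and $z_j$.
Each of these $2m$ edge sets is a cut of $K$ that separates its terminals, and so it carries net flow $N(K)$.
This has three consequences:
\begin{itemize}\itemsep0pt
\item All $t_j$ and $t_j'$ are at least $|N(K)|$ and have the parity of $N(K)$.
\item At most one of them is zero, since otherwise $F$ is not connected.
\item For $i\ge2$ we have $t_j-t_j'=2N(K_j)$.
\end{itemize}
Thus $\frac12(t_j+t_j')\ge2-[N(K)\ne0]+[N(K_j)\ne0]$ for all $j$, with at most one exception, for which the inequality fails by at most $2$.
The in-degrees of $z_0,\dots,z_m$ in $F$ sum to at least $\frac12\sum_j(t_j+t_j')$.

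Let $\varphi_i$ be the fraction of the $m^{h-i}$ copies $K$ of $H_i$ with $N(K)\ne0$.
Summing over all copies gives
\[
c(F)\ \ge\ m^h\sum_{i=1}^h\Bigl(2-\varphi_i+\varphi_{i-1}-\tfrac2m\Bigr)\ \ge\ m^h\Bigl(2h-1-\tfrac{2h}{m}\Bigr).
\]
For large $m$ and $h$, this is at least $(2-\frac\varepsilon2)\,w(V)$.

Finally, let $M$ be a positive integer, and replace each vertex $v$ by a directed path with $Mw(v)+1$ vertices.
The edges that entered $v$ now enter the first vertex of this path, and those that left $v$ now leave its last vertex.
Setting $x_e=1$ on the new edges gives an LP solution with $x(\delta^-(v))=1$ for all $v$; note that every cut that splits one of the paths contains an edge of value $1$.
The new digraph has $Mw(V)+|V|$ vertices, and each of its tours has at least $(2-\frac\varepsilon2)Mw(V)$ edges.
For large $M$ the lemma follows.
\end{proof}

\section{The main result}\label{sect:main}

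It remains to translate the bounds on the number of visits into bounds on the cost.

\begin{theorem}\label{thm:main}
Every node-weighted instance of ATSP has a tour of cost at most
\[
\lp+2w(V)\ \le\ 3\,\lp.
\]
If \eqref{eq:lp} has an optimum solution $x$ with $x(\delta^-(v))\notin(1,\frac32)$ for all vertices $v$ of positive weight, then there is a tour of cost at most $2\,\lp$.
\end{theorem}

\begin{proof}
Let $x$ be an optimum solution, and write $d_v:=x(\delta^-(v))\ge1$.
Then $\lp=\sum_vw(v)\,d_v\ge w(V)$.
By Theorem~\ref{thm:visits}, there is a tour of cost at most $\sum_vw(v)(\lceil d_v\rceil+1)$.
We always have $\lceil d_v\rceil+1\le d_v+2$.
If $d_v=1$ or $d_v\ge\frac32$, we also have $\lceil d_v\rceil+1\le2d_v$.
\end{proof}

\begin{corollary}\label{cor:two}
On node-weighted instances, and in particular on unweighted digraphs, the integrality ratio of \eqref{eq:lp} is at most $3$.
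On node-weighted instances with $\lp=w(V)$, and on unweighted digraphs with $\lp=|V|$, it is exactly $2$.
\end{corollary}

\begin{proof}
If $\lp=w(V)$, then every optimum solution has $x(\delta^-(v))=1$ for all $v$ of positive weight.
Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:lower}.
\end{proof}

Next, let $s,t\in V$ be distinct, and suppose that we want to cover all vertices by exactly $k$ walks from $s$ to $t$.
The case $k=1$ is the path version of ATSP.
The natural relaxation asks for a cheapest $s$-$t$-flow $x$ of value $k$ with $x(\delta^-(U))\ge1$ for all $\emptyset\ne U\subseteq V\setminus\{s\}$.
Christalla and Traub~\cite{ChrT26} obtain an integrality ratio of $O(k)$ for this problem with general costs, and ask whether it is bounded by a constant.
For node weights the answer is affirmative.

\begin{corollary}
On node-weighted instances, this relaxation has integrality ratio at most $3$, for every $k\ge1$.
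\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:visits} with $r=s$ to an optimum solution $x$.
By (iii), the resulting multi-set $F$ costs at most $3c(x)$.
By (i) and (ii), adding $k$ copies of $(t,s)$ makes $(V,F)$ connected and Eulerian.
Removing these copies from an Eulerian walk leaves $k$ walks from $s$ to $t$ that cover $V$.
\end{proof}

For general costs, Theorem~\ref{thm:laminar} has the following consequence.

\begin{corollary}\label{cor:depth}
If every vertex of a strongly laminar instance belongs to at most $h\ge1$ sets of $\Lscr$, then there is a tour of cost at most $(h+1)\,\lp$.
\end{corollary}

\begin{proof}
Each $L\in\Lscr$ is a proper subset of at most $h-1$ sets of $\Lscr$.
So \eqref{eq:D} implies $\sum_{W\in\Lscr}D_W\le(h-1)\,\lp$.
\end{proof}

Our results narrow down where an integrality ratio above $2$ could come from.
By Theorem~\ref{thm:main}, an unweighted digraph with such a ratio must satisfy $|V|<\lp<2|V|$, and every optimum LP solution must have a vertex with in-flow strictly between $1$ and $\frac32$.
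By Theorem~\ref{thm:laminar}, for general costs the only loss beyond the factor $2$ comes from second visits to sets of the laminar family.
Whether these losses can be avoided remains open.
It would also be interesting to find the arborescence of Theorem~\ref{thm:arborescence} in polynomial time, which would make all bounds in this paper algorithmic.

\end{document}
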